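\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CZ}{\mathcal{Z}}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Tr}{Tr}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Notation}[Theorem]{Notation}

\begin{document}

\title{AF $C^*$-algebras from groupoids over three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

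\begin{abstract}
We construct minimal principal \'etale Lie groupoids over an arbitrary closed connected orientable three-manifold, and prove that their twisted $C^*$-algebras include all infinite dimensional simple unital AF algebras. In fact they include every unital, stably finite, classifiable $C^*$-algebra with torsion free $K_0$-group, and in particular the Jiang--Su algebra. The proof combines the wrinkling theorem of Eliashberg and Mishachev with the classification of simple nuclear $C^*$-algebras. Thus every such manifold is the spectrum of a $C^*$-diagonal in each of these algebras.
\end{abstract}

\maketitle

\section{Introduction}

A Bratteli diagram presents an AF algebra as the $C^*$-algebra of an equivalence relation on a totally disconnected space. By the work of Kumjian and Renault (\cite{kum,ren3}), other presentations by twisted topologically principal \'etale groupoids correspond to other Cartan subalgebras. The unit space is the spectrum of the subalgebra, and the groupoid is principal precisely when the subalgebra is a $C^*$-diagonal. One would like to know how much of the groupoid, or even of its unit space, is determined by the algebra.

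The first surprise was Blackadar's diagonal in the CAR algebra whose spectrum is the product of a circle and a Cantor set (\cite{bla}). Certain AF algebras are crossed products of actions on the circle with nontrivial isotropy (\cite{kum2,bratkish}). Motivated by a question of Evans and Sims (\cite{evanssims}), Mitscher and Spielberg found nonprincipal groupoids over the Cantor set whose $C^*$-algebras are the Effros--Shen algebras (\cite{mitspi}). They identified these algebras by computing the Elliott invariant and appealing to classification, and we follow the same plan. More recently Kopsacheilis and Winter found principal examples over the Cantor set for the CAR algebra (\cite{kopwin}).

The question makes sense for all classifiable $C^*$-algebras. Li proved that they have Cartan subalgebras (\cite{li}), and Evington and Sibbel that they have diagonals (\cite{evisib}). Diagonals in the Jiang--Su algebra were also constructed in \cite{dps,obwin}. Much less is known about which spectra can occur. The result closest to ours is Li's theorem that a unital, stably finite, classifiable algebra with torsion free $K_0$ and trivial $K_1$ has a diagonal whose spectrum is the Menger curve (\cite{li2}). Manifolds occur as spectra in particular algebras, such as crossed products by minimal diffeomorphisms. As far as we know it was open whether the CAR algebra, the Effros--Shen algebras or the Jiang--Su algebra have a diagonal whose spectrum is a manifold.

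In this paper we prove that \emph{if $A$ is a unital, stably finite, classifiable $C^*$-algebra with $K_0(A)$ torsion free, and $M$ is a closed connected orientable three-manifold, then $A$ has a $C^*$-diagonal with spectrum $M$} (Theorem \ref{main theorem}). The groupoid is a Lie groupoid. There is no restriction on $K_1(A)$, on the traces, or on their pairing with $K_0(A)$. So all of these algebras, including all infinite dimensional simple unital AF algebras, come from smooth equivalence relations on $S^3$, and equally well from smooth equivalence relations on the three-torus. We do not treat torsion in $K_0$, or purely infinite algebras.

The usual inductive limit constructions change the spectrum at every stage. We keep it fixed. Our groupoid is the equivalence relation defined by a sequence of local diffeomorphisms $M\to N_1\to N_2\to\cdots$, where each $N_k$ is a non-Hausdorff manifold obtained by attaching balls to a punctured copy of $\IR^3$. The difficulty is that local diffeomorphisms of compact manifolds are rigid, whereas we must prescribe how many times each ball is covered. The wrinkling theorem (\cite{em}) gives a map with the right multiplicities, but with singularities. We turn each singularity into an extra ball of the target, and arrange that the $K$-theory class of this ball is annihilated at the next stage. Three further ideas are borrowed. Presenting $K_0$ and $K_1$ as the kernel and cokernel of a map defined on a dimension group goes back to Elliott (\cite{ell}). Controlling traces by concentrating multiplicity near finitely many points is modelled on Goodearl's algebras (\cite{good2}). Finally, the twist removes the Bott class of $\IR^3$, as in Rosenberg's computation for continuous trace algebras over $S^3$ (\cite{ros}).

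The paper is organized as follows. Section \ref{s background} collects the results we quote. Section \ref{s blocks} introduces the manifolds $N_k$ and proves the existence theorem for maps between them. In section \ref{s examples} we build the groupoid and its twist. Sections \ref{s K stage} and \ref{s K limit} compute $K$-theory, and section \ref{s measures} determines the invariant measures. The main theorem is deduced in section \ref{s identifying}.

\section{Background on groupoids and immersions}\label{s background}

We call a unital $C^*$-algebra \emph{classifiable} if it is separable, simple and infinite dimensional, has finite nuclear dimension, and satisfies the UCT. If such an algebra $A$ is stably finite, its tracial states form a nonempty metrizable Choquet simplex $T(A)$. Let $\rho_A:K_0(A)\to\Aff T(A)$ be the pairing.

\begin{Theorem}[{\cite[Corollary D]{tww}}]\label{classification}
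Two unital, stably finite, classifiable $C^*$-algebras are isomorphic if their invariants $(K_0,[1]_0,K_1,T,\rho)$ are isomorphic.
\end{Theorem}

The positive cone has been omitted because it consists of $0$ and the elements on which $\rho$ is strictly positive (\cite{win2,ror}).

A \emph{twist} over an \'etale groupoid $G$ is a Hermitian line bundle $\Sigma$ over $G$ with a continuous, associative, unitary multiplication $\Sigma_\alpha\otimes\Sigma_\beta\to\Sigma_{\alpha\beta}$. We write $C^*(G,\Sigma)$ for the reduced algebra and $\IE$ for its expectation onto $C_0(G^{(0)})$. We use the same letter for the restriction of $\Sigma$ to a subgroupoid. If $G$ is principal then $C_0(G^{(0)})$ is a diagonal, and the tracial states are the functionals $\mu\circ\IE$ with $\mu$ an invariant probability measure. If $G$ is also minimal then $C^*(G,\Sigma)$ is simple. See \cite{kum,ren,ren3}.

Manifolds are smooth and second countable. They are Hausdorff, except for those denoted by $N$, $N'$ or $N_k$. An \emph{immersion} will always mean an orientation preserving local diffeomorphism of oriented three-manifolds. A \emph{ball} is a closed smooth three-ball. A map on a closed set is understood to be defined on a neighborhood of it. For an immersion $\phi$ we put $\phi_*f(y)=\sum_{\phi(z)=y}f(z)$.

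A surjective immersion $\pi:Z\to N$ defines a principal \'etale groupoid
\[
R(\pi)=\{(z,z')\in Z\times Z:\pi(z)=\pi(z')\}.
\]
For any twist, $C^*(R(\pi),\Sigma)$ has spectrum $N$, and the irreducible representation at $y$ is onto the compact operators on $\ell^2(\pi^{-1}(y))$ (\cite{hks}). Hence each $x\in K_0(C^*(R(\pi),\Sigma))$ has a \emph{rank function} $\rk x:N\to\IZ$. Restricting to a clopen subset of $Z$ that maps onto $N$ gives a full corner.

Suppose that $\phi:N\to N'$ is an immersion, and that $\pi':Z'\to N'$ is a surjective immersion with $Z$ open in $Z'$ and $\pi'|_Z=\phi\pi$. Then $R(\pi)$ is an open subgroupoid of $R(\pi')$. The representation at $y'$ restricts to the sum of the representations at the points of $\phi^{-1}(y')$. So for any twist over $R(\pi')$ the image $x'$ of $x$ satisfies
\begin{equation}\label{eq rank}
\rk x'=\phi_*\rk x.
\end{equation}

Let $V$ be an oriented three-manifold without boundary that is homotopy equivalent to a finite wedge of two-spheres. The Chern character and Poincar\'e duality give
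\[
K_0(C_0(V))=0,\qquad K_1(C_0(V))\cong H_2(V)\oplus\IZ.
\]
Let $f:V\to V'$ be an immersion of two such manifolds, and let $\Sigma$ be a twist over the groupoid of the map $V\sqcup V'\to V'$. Let $L$ be its restriction to the graph of $f$. Then $C_0(V')$ is a full corner, and the inclusion of $C_0(V)$ induces multiplication by $L^{\pm1}$ followed by the wrong way map $f_!$ (\cite{consk}). In the above coordinates this is
\begin{equation}\label{eq push}
(a,t)\mapsto\bigl(f_*a,\ t\pm\langle c_1(L),a\rangle\bigr),
\end{equation}
with a universal sign that will play no role.

Finally we need two existence theorems from differential topology. Let $\Delta$ be the closed unit ball of $\IR^2\times\IR$, and put
\[
\omega(y,z)=\bigl(y,\ z^3+3(|y|^2-1)z\bigr).
\]
A smooth map $f$ from a compact three-manifold $W$ to $\IR^3$ is \emph{wrinkled} if it is a local diffeomorphism outside finitely many disjoint balls in $\Int W$, the \emph{wrinkles}, with the following property. Near each wrinkle there are coordinates in which the wrinkle is $\Delta$ and $f=g\circ\omega$, where $g$ is a local diffeomorphism defined near $\omega(\Delta)$.

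\begin{Theorem}\label{h principle}
Let $V$ be a connected oriented three-manifold whose boundary is a finite, possibly empty, union of two-spheres. Let $B\subseteq\IR^3$ be open, and let $f:V\to B$ be a continuous map that is an immersion near $\partial V$.
\begin{enumerate}[(i)]
\item If $V$ is not compact, then $f$ is homotopic, relative to a neighborhood of $\partial V$, to an immersion.
\item If $V$ is compact, there is a wrinkled map $V\to B$ that equals $f$ near $\partial V$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Orientable three-manifolds are parallelizable, and $\pi_2(SO(3))=0$. So the derivative of $f$ near $\partial V$ extends to an orientation preserving bundle isomorphism $TV\to f^*TB$. Given this, (i) is the relative form of Hirsch's theorem (\cite{hirsch}, \cite[Section 7.2]{embook}), and (ii) is the relative wrinkling theorem of \cite{em}.
\end{proof}

\section{Blocks and their immersions}\label{s blocks}

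From now on $M$ is a closed connected oriented three-manifold.

\begin{Definition}
Let $P\subseteq\IR^3$ be finite and let $B=\IR^3\setminus P$. A \emph{cell} over $B$ is a pair $c=(D_c,\iota_c)$, where $D_c$ is an oriented ball and $\iota_c$ is an immersion of a neighborhood of $\partial D_c$ into $B$. For $y\notin\iota_c(\partial D_c)$ let $w_c(y)$ be the winding number of $\iota_c|_{\partial D_c}$ about $y$. Put
\[
b(c)=(w_c(p))_{p\in P}\in\IZ^P.
\]
This is the class of $\iota_c|_{\partial D_c}$ in $\pi_2(B)=H_2(B)=\IZ^P$.
\end{Definition}

\begin{Definition}
Let $\CC$ be a finite family of cells over $B$. For $c\in\CC$ let $O_c\cong S^2\times\IR$ be a thin open collar on the outside of $D_c$, and put $Z=B\sqcup\bigsqcup_c(D_c\cup O_c)$. The \emph{block} $N$ with base $B$ and cells $\CC$ is the quotient of $Z$ obtained by identifying each $z\in O_c$ with $\iota_c(z)$. We call $Z$ a \emph{standard atlas} of $N$. The \emph{branch set} is $\beta(N)=\bigcup_c(\partial D_c\cup\iota_c(\partial D_c))$.
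\end{Definition}

As a set $N=B\sqcup\bigsqcup_cD_c$. It is a non-Hausdorff manifold that does not depend on the collars, and $Z\to N$ is an immersion. The branch set is closed and nowhere dense. A point outside it can be separated from every other point. For $y\in N\setminus\beta(N)$ put
\[
\langle c,y\rangle=\begin{cases}1,&y\in D_c,\\ -w_c(y),&y\in B,\\ 0,&\text{otherwise.}\end{cases}
\]
This is locally constant, so $\langle c,U\rangle$ is defined for each ball $U\subseteq N\setminus\beta(N)$.

\begin{Definition}
A block is \emph{admissible} if its cells are divided into \emph{main} and \emph{auxiliary} cells, and each auxiliary cell $e$ satisfies $b(e)=0$ and has a \emph{marked point} $h_e\in B\setminus\beta(N)$ such that
\[
w_e(h_e)>0,\qquad w_{e'}(h_e)\ge0\ \text{ for all auxiliary }e'.
\]
We also regard $M$ as an admissible block. It has empty base and branch set, $P=\varnothing$, and a single main cell $M$, with $\langle M,y\rangle=1$ and $b(M)=0$.
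\end{Definition}

Let $\phi:N\to N'$ be an immersion of blocks. A \emph{copy} of a cell $c'$ of $N'$ is a ball in $N\setminus\beta(N)$ that $\phi$ maps diffeomorphically onto $D_{c'}$. We call $\phi$ \emph{cellular} if the preimage of each cell is a finite union of copies. In that case we define $\Phi:\IZ^{\CC}\to\IZ^{\CC'}$ by
\begin{equation}\label{eq Phi}
\Phi(c)_{c'}=\sum_{D\text{ a copy of }c'}\langle c,D\rangle .
\end{equation}

We need two lemmas before constructing cellular immersions. The first adds sheets.

\begin{Lemma}\label{fingers}
Let $(D,\iota)$ be a cell over $B$, and let $f_1,\ldots,f_s$ be immersions of balls into $B$. There are a ball $D'\subseteq\Int D$ and an immersion $\psi:D\setminus\Int D'\to B$, equal to $\iota$ near $\partial D$, such that the interior of $D\setminus D'$ contains disjoint balls on which $\psi$ is given by $f_1,\ldots,f_s$. The cells $(D,\iota)$ and $(D',\psi)$ have the same value of $b$.
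\end{Lemma}

\begin{proof}
Embed the domains of the $f_i$ disjointly in $\Int D$, preserving orientation, and join them to $\partial D$ by disjoint arcs. Define $\psi$ by $\iota$ near $\partial D$ and by $f_i$ near the balls. Since $B$ is connected and all maps preserve orientation, $\psi$ extends to an immersion of a neighborhood of the arcs. The union of $\partial D$, the arcs and the balls collapses to $\partial D$, so a thin regular neighborhood of it is a collar. Let $D'$ be the closure of the complement of this collar. The last assertion holds because $\psi$ is a homotopy in $B$.
\end{proof}

The second lemma encloses each wrinkle in a cell that can be reproduced elsewhere.

\begin{Lemma}\label{wrinkle cells}
Let $W$ be compact and connected with nonempty boundary. Let $f:W\to B$ be wrinkled, and an immersion near $\partial W$. Let $X\subseteq B$ be a compact set containing the images of the wrinkles, with $f(W)\not\subseteq X$. Then the wrinkles lie in the interiors of disjoint balls $D_e\subseteq\Int W$, one for each wrinkle, such that the cells $e=(D_e,f)$ have the following properties.
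\begin{enumerate}[(i)]
\item $b(e)=0$. Moreover $w_e\ge0$ outside $X$, and $w_e>0$ on a nonempty open subset of $B\setminus X$.
\item There are a ball $\widetilde D_e$ containing $D_e$ in its interior, and immersions
\[
f_e^-:\widetilde D_e\to B,\qquad f_e^+:\widetilde D_e\setminus\Int D_e\to B,
\]
such that $f_e^+=f_e^-$ near $\partial\widetilde D_e$ and $f_e^+=f$ near $\partial D_e$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The complement of the wrinkles is connected, so $f$ preserves orientation there. Consider one wrinkle. Since $\omega$ commutes with reflections in $y$, we may assume that its coordinates, and hence $g$, preserve orientation. Put
\[
\Delta_\eta=\{|y|^2+z^2\le1+\eta\},\qquad E_\eta=\{|y|^2+z^2/4\le1+\eta\}.
\]
Then $\omega(E_0)=\omega(\Delta)$. So for small $\eta>0$ the map $g\circ\omega$ is defined near $E_\eta$, and $\Delta_\eta$ lies in the coordinate neighborhood.

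On each vertical chord of $E_\eta$ the second component of $\omega$ has positive derivative at both ends, and is larger at the top than at the bottom. It can therefore be changed, away from the ends, to a function with positive derivative. No change is needed if $|y|>1$. The possible changes form a convex set, so a partition of unity in $y$ gives an immersion $\omega^-$ that equals $\omega$ outside a compact subset of $\Int E_\eta$. It satisfies $\omega^-(E_\eta)\subseteq\omega(E_\eta)$.

The balls $\Delta_\eta$ and $E_\eta$ touch along their common equator. Choose an arc $\alpha$ in $\Int W$ that leaves $\Delta_\eta$ radially at a point of this equator, and ends at a point mapped outside $X$. For small $\eta$ we can do this for all wrinkles so that the sets $\Delta_\eta\cup\alpha$ are disjoint and contractible. Let $D_e$ be a thin regular neighborhood of $\Delta_\eta\cup\alpha$ in $W$. Since $f$ maps $D_e$ into $B$, we have $b(e)=0$. For $y\notin X$ the number $w_e(y)$ is the degree of $f|_{D_e}$ at $y$, and all preimages count positively. This gives (i).

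Now attach a tubular neighborhood of $\alpha$ to a neighborhood of $E_\eta$ in $\IR^3$, near the initial point of $\alpha$. Both $g\circ\omega$ and $g\circ\omega^-$ extend over the tube by $f$. Let $\widetilde D_e$ be a regular neighborhood of $E_\eta\cup\alpha$ in the resulting manifold. If $D_e$ was chosen thin enough, it lies in $\Int\widetilde D_e$. The two extensions are the maps $f_e^+$ and $f_e^-$ of (ii).
\end{proof}

Suppose that a map into a block having $e$ as a cell is given by $f_e^-$ on some ball. We may replace it there by $f_e^+$ on $\widetilde D_e\setminus D_e$, and by the identity on $D_e$. This creates one new copy of $e$, and we call it \emph{inserting} $e$.

\begin{Proposition}\label{connecting}
Let $N$ be an admissible block, with punctures $P$ and cells $\CC$. Let $\CU$ be a finite family of disjoint balls in $N\setminus\beta(N)$, called \emph{sites}, such that each cell contains a site and each marked point lies in a site. Let $P'\supseteq P$ and $J\ne\varnothing$ be finite, and let $b':\IZ^J\to\IZ^{P'}$ be a homomorphism. For $U\in\CU$ let $m(U)\in\IZ^J$ have all entries positive. Put
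\[
\Phi_0(c)=\sum_{U\in\CU}\langle c,U\rangle\,m(U),
\]
and assume that $b'(\Phi_0(c))=b(c)$ for all $c\in\CC$, and that $\Phi_0(c)=0$ for auxiliary $c$. Let $Q\subseteq N$ be compact and let $\epsilon>0$.

Then there are an admissible block $N'$ with base $B'=\IR^3\setminus P'$, whose main cells are indexed by $J$ and satisfy $b(j)=b'(j)$, and a cellular immersion $\phi:N\to N'$ with the following properties.
\begin{enumerate}[(1)]
\item Every copy of a main cell lies in a site, and $U$ contains exactly $m(U)_j$ copies of the cell $j$.
\item $\Phi(c)=0$ for every auxiliary cell $c$ of $N$.
\item A small sphere about $p\in P$ is mapped into $B'$, and its class in $H_2(B')=\IZ^{P'}$ is the basis vector $p$.
\item For each $y\in N'$ there are integers $t_j\ge0$, $j\in J$, and a subset $S$ of $\phi^{-1}(y)\cap\bigcup\CU$, such that
\[
|S\cap U|=\sum_jt_j\,m(U)_j\quad(U\in\CU),\qquad
|(\phi^{-1}(y)\cap Q)\setminus S|\le\epsilon\sum_jt_j.
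\]
\end{enumerate}
In particular, $\phi(Q)\subseteq\phi(U)$ for every site $U$.
\end{Proposition}

\begin{proof}
Theorem \ref{h principle}(i), applied to $S^2\times\IR$, gives for each $j\in J$ a cell $(D_j,\iota_j)$ over $B'$ with $b(j)=b'(j)$. In the interior of each site $U$ choose disjoint balls, $m(U)_j$ of them identified with $D_j$ for each $j$. We call them the main copies. Near their boundaries we define $\phi$ by $\iota_j$.

Several times we will apply Lemma \ref{fingers} to a cell $j$, and use the result in all of its copies at once. This extends $\phi$ over a shell in each copy, and replaces $j$ and its copies by smaller ones. We call this \emph{shrinking} $j$.

\emph{Step 1: the base.} This step is omitted if $N=M$. Let $V$ be $B$ with the interiors of the main copies removed. It deformation retracts onto the union of its boundary spheres, small spheres about the points of $P$, and a tree joining them. So $\phi$ extends to a continuous map $V\to B'$ satisfying (3). By Theorem \ref{h principle}(i) we may take this extension to be an immersion.

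\emph{Step 2: the cells.} For $c\in\CC$ let $W_c$ be $D_c$ with the interiors of the main copies removed. If $N=M$, read $M$ for $D_c$. Near $\partial D_c$ we must put $\phi=\phi\circ\iota_c$, which is defined because $\iota_c(\partial D_c)$ misses the sites. The homology class of $\iota_c$ in $V$ is determined by its winding numbers about the punctures and the main copies. Hence the class of $\phi\circ\iota_c$ in $H_2(B')$ is
\[
b(c)+\sum_{U\subseteq B}w_c(U)\,b'(m(U))=\sum_{U\subseteq D_c}b'(m(U)),
\]
where the equality is the hypothesis $b'(\Phi_0(c))=b(c)$. So $\phi|_{\partial W_c}$ has total class zero. This also holds if $N=M$. Since $B'$ is simply connected, this class is the only obstruction to extending $\phi$ continuously over $W_c$. By Theorem \ref{h principle}(ii) there is a wrinkled extension $W_c\to B'$.

\emph{Step 3: auxiliary cells.} Let $X\subseteq B'$ be the union of the images of all the wrinkles. Fix $j_0\in J$, and shrink it so that the new shell covers a ball in $B'\setminus X$. Each $D_c$ contains a copy of $j_0$, so Lemma \ref{wrinkle cells} now applies to each of the enlarged manifolds $W_c$. The resulting cells $e$ will be the auxiliary cells of $N'$. We redefine $\phi$ on $D_e$ to be the identity map onto the cell $e$. This removes all the singularities.

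\emph{Step 4: balancing.} At present each new auxiliary cell $e$ has exactly one copy, and it lies in a cell of $N$. Shrink $j_0$ again, so that the new shell contains many balls on which $\phi$ is given by $f_e^-$, for every $e$. Each site contains such a shell.

Insert $e$ once in each site that contains a marked point. Let $c$ be an auxiliary cell of $N$. By admissibility, the copies of $e$ in $B$ contribute at most $-1$ to $\Phi(c)_e$, while those in $D_c$ contribute $0$ or $1$. So we can make $\Phi(c)_e=0$ by inserting further copies of $e$ in a site contained in $D_c$. This has no effect on the other cells of $N$. The number of insertions needed is determined by the numbers $w_c(U)$, so we may assume that the shell had room for them. Since $\Phi_0(c)=0$, property (2) now holds.

\emph{Step 5: domination.} Call the present main copies \emph{plugs}. The map $\phi$ outside the plugs will not be changed again. By compactness and local injectivity, its restriction to $Q$ has fibers of cardinality at most some $C$. It takes its values in the union of the auxiliary cells and a compact set $Q'\subseteq B'$.

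Choose an integer $L\ge C/\epsilon$, and cover $Q'$ by finitely many balls in $B'$. Shrink each $j\in J$ once more, using each of these balls $L$ times and each $f_e^-$ $L$ times. Insert $e$ in each of the latter balls. The cells $j$ obtained in this way are the main cells of $N'$, and $\phi$ is the identity on their copies. The immersion $\phi$ is now defined and cellular, and (1) and (3) hold.

On all plugs of type $j$, $\phi$ is given by one and the same map $\psi_j$. The copies of $e$ inside plugs change $\Phi(c)_e$ by a linear combination of the entries of $\Phi_0(c)$. So (2) persists. For (4), put $t_j=|\psi_j^{-1}(y)|$ and let $S$ be the set of preimages of $y$ in the plugs. If $y$ has any other preimage in $Q$, then it lies in $Q'$ or in an auxiliary cell. In that case $t_j\ge L$ for all $j$, while there are at most $C\le\epsilon L$ other preimages in $Q$.

Lemma \ref{wrinkle cells}(i) allows us to choose marked points $h_e\in B'\setminus(X\cup\beta(N'))$, so $N'$ is admissible. Finally, if $y\in\phi(Q)$ then (4) forces $\sum_jt_j>0$, and so $y$ has a preimage in every site.
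\end{proof}

\section{The examples}\label{s examples}

Fix a unital, stably finite, classifiable $C^*$-algebra $A$ with $K_0(A)$ torsion free. Write $T=T(A)$ and $u=[1_A]_0$. For $a\in\Aff T$ we write $a\gg0$ if $a$ is strictly positive.

\begin{Notation}\label{notation Lambda}
Choose an exact sequence $0\to F\to H\to K_1(A)\to0$ in which $F$ and $H$ are free abelian of countably infinite rank. We identify a basis of $H$ with a subset $P_\infty$ of $\IR^3$. Put
\[
\Lambda=K_0(A)\oplus\IZ z\oplus F.
\]
Let $b:\Lambda\to F\subseteq H$ and $\delta:\Lambda\to\IZ$ be the projections onto the last and middle summands. Thus
\[
\ker b\cap\ker\delta=K_0(A),\qquad H/b(\Lambda)\cong K_1(A).
\]
Extend $\rho_A$ to $\rho:\Lambda\to\Aff T$ by sending $z$ to $0$, and a basis of $F$ onto a dense subset. Put $\Lambda^+=\{0\}\cup\{g:\rho(g)\gg0\}$.
\end{Notation}

The group $\Lambda$ is torsion free and $\rho$ has dense range, so $\Lambda$ is a simple dimension group (\cite[Chapter 14]{good}). By \cite{ehs} we may write $\Lambda=\varinjlim\IZ^{J_i}$, where the connecting matrices have all entries positive. Extend $\rho$ linearly to each $\IR^{J_i}$. We will use the following fact:
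\begin{equation}\label{eq positivity}
\begin{gathered}
\text{if $v\in\IR^{J_i}$ and $\rho(v)\gg0$, then for large $i'$}\\
\text{all entries of the image of $v$ in $\IR^{J_{i'}}$ are positive.}
\end{gathered}
\end{equation}
For integer vectors this follows from the definition of $\Lambda^+$. In general, apply it to a multiple of a rational vector $v'\le v$ with $\rho(v')\gg0$.

We will construct blocks $N_0=M,N_1,N_2,\ldots$ and cellular immersions $\phi_k:N_k\to N_{k+1}$. We write $P_k$, $B_k$, $\CC_k$ and $\Phi_k$ for the associated data, and $q_k:M\to N_k$ for the composition. For $f\in C(M,\IR)$ put $f^{(k)}=(q_k)_*f$. This function is bounded. It is continuous outside $\beta(N_k)$, because $q_k$ is a finite covering over a neighborhood of any point that is separated from all the others.

\begin{Proposition}\label{construction}
There exist admissible blocks $N_k$ and cellular immersions $\phi_k$ as above, homomorphisms $\gamma_k:\IZ^{\CC_k}\to\Lambda$, finite sets $Y_k\subseteq N_k\setminus\beta(N_k)$ with weights $\lambda_k:Y_k\to\Lambda^+\setminus\{0\}$, and increasing finite sets $\CF_k\subseteq C(M,\IR)$ with dense union, such that the following hold. Here
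\[
\theta_k(f)=\sum_{y\in Y_k}f^{(k)}(y)\,\rho(\lambda_k(y))\in\Aff T.
\]
\begin{enumerate}[(a)]
\item $\gamma_0(M)=u$, $\gamma_{k+1}\Phi_k=\gamma_k$, and the $\gamma_k$ induce an isomorphism of $\varinjlim(\IZ^{\CC_k},\Phi_k)$ onto $\Lambda$. The range of $\gamma_1$ contains $z$.
\item The sets $P_k$ increase to $P_\infty$, $b(c)=b(\gamma_k(c))$ for $c\in\CC_k$, and $\phi_k$ satisfies Proposition \ref{connecting}(3).
\item $\sum_{y\in Y_k}\langle c,y\rangle\lambda_k(y)=\gamma_k(c)$ for $c\in\CC_k$.
\item If $V\subseteq M$ is open and nonempty and $y\in N_j$, then for some $k$ the image of $y$ in $N_k$ lies in $q_k(V)$.
\item $\|\theta_{k+1}(f)-\theta_k(f)\|<2^{-k}$ for $f\in\CF_k$.
\item If $f\in\CF_k$ and $\theta_k(f)\gg0$, then $f^{(k+1)}\ge0$.
\item For each $g\in\Lambda$ and all large $k$, there is $f\in\CF_k$ with $\|\theta_k(f)-\rho(g)\|<2^{-k}$.
\end{enumerate}
\end{Proposition}

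\begin{proof}
Fix a base $V_1,V_2,\ldots$ of nonempty open subsets of $M$, a dense sequence in $C(M,\IR)$, and enumerations of $\Lambda$ and $P_\infty$. When $N_j$ has been constructed, fix an increasing sequence of compact sets covering it.

For $k\ge1$ the main cells of $N_k$ will be indexed by $J_{i_k}$, where $i_1<i_2<\cdots$. The map $\gamma_k$ will be the canonical map on main cells, and zero on auxiliary cells. All main cells will lie in $q_k(M)$.

To begin, let $Y_0$ be one point with weight $u$, let $\CF_0=\varnothing$, and let the only site be a ball about this point. Choose $i_1$ so that $z$ comes from $\IZ^{J_{i_1}}$, and $u$ comes from a vector $m$ with positive entries. Choose $P_1$ so that $b$ maps $\IZ^{J_{i_1}}$ into $\IZ^{P_1}$. Since $b(u)=0$, Proposition \ref{connecting} gives $N_1$ and $\phi_0$. Now suppose that $N_k$ has been constructed, with $k\ge1$.

\emph{Points and functions.} Choose $Y_k$ to contain the marked points, a point $y_c$ in the interior of each cell $c$, and a point of $q_k(V_i)$ for each $i\le k$. Form $\CF_k$ by adding to $\CF_{k-1}$ the $k$th function of the dense sequence, and the following further functions. Let $g$ be one of the first $k$ elements of $\Lambda$, and suppose that $g=\gamma_k(v)$ for some $v\in\IZ^{J_{i_k}}$. We add a function $f$ with $f^{(k)}(y_c)=v_c$ for main $c$, and $f^{(k)}=0$ on the rest of $Y_k$. It exists because $y_c\in q_k(M)$.

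\emph{Weights.} Choose nonzero $\lambda,\lambda'\in\Lambda^+$ such that $\lambda-n\lambda'$ is positive and nonzero, where $n=\sum_{c,y}|\langle c,y\rangle|$. Give weight $\lambda$ to the marked points, and weight $\lambda'$ to all other points except the $y_c$. Then (c) determines $\lambda_k(y_c)$.

If $c$ is auxiliary, admissibility gives $\lambda_k(y_c)\ge\lambda-n\lambda'>0$. We may take $\|\rho(\lambda)\|$ as small as we like. As it tends to zero, $\rho(\lambda_k(y_c))$ tends to $\rho(\gamma_k(c))\gg0$ for main $c$, and all other weights tend to zero. So we can arrange that all weights are positive, and that
\begin{equation}\label{eq half}
\Bigl\|\theta_k(f)-\sum_{c\text{ main}}f^{(k)}(y_c)\,\rho(\gamma_k(c))\Bigr\|<2^{-k}\qquad(f\in\CF_k).
\end{equation}
This gives (g).

\emph{Sites.} Choose $\eta>0$ so that $\eta\sum_y\|\rho(\lambda_k(y))\|<2^{-k-1}$, and so that
\[
\sum_{y\in Y_k}(f^{(k)}(y)-2\eta)\,\rho(\lambda_k(y))\gg0
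\]
for each $f\in\CF_k$ with $\theta_k(f)\gg0$. Choose disjoint sites $U_y$ about the points $y\in Y_k$, on which each $f^{(k)}$, $f\in\CF_k$, varies by less than $\eta$. We also require $U_y\subseteq q_k(V_i)$ whenever $y\in q_k(V_i)$ and $i\le k$.

\emph{Multiplicities.} By \eqref{eq positivity} we can choose $i_{k+1}>i_k$ and vectors $m(y)\in\IZ^{J_{i_{k+1}}}$ representing $\lambda_k(y)$, with all entries positive, such that:
\begin{itemize}
\item $\sum_y\langle c,y\rangle m(y)$ is the image of $c$ under the connecting matrix if $c$ is main, and is zero if $c$ is auxiliary;
\item $\sum_y(f^{(k)}(y)-2\eta)\,m(y)_j>0$ for all $j$, whenever $f\in\CF_k$ and $\theta_k(f)\gg0$.
\end{itemize}
Let $P_{k+1}\supseteq P_k$ contain the first $k$ points of $P_\infty$, and be so large that $b$ maps $\IZ^{J_{i_{k+1}}}$ into $\IZ^{P_{k+1}}$. Let $Q\subseteq N_k$ be compact and contain $q_k(M)$ and the images of the $k$th compact subsets of $N_1,\ldots,N_k$. Choose $\epsilon>0$ with $\epsilon\sup|f^{(k)}|\le\eta$ for $f\in\CF_k$. Proposition \ref{connecting} now gives $N_{k+1}$ and $\phi_k$. Some site lies in $q_k(M)$, so the new main cells lie in $q_{k+1}(M)$.

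It remains to check the conclusions. Property (b) is clear. The main coordinates of $\Phi_k$ are given by the connecting matrix, so $\gamma_{k+1}\Phi_k=\gamma_k$. If $\gamma_k(x)=0$, then some image of $x$ involves only auxiliary cells, and the next image is zero by Proposition \ref{connecting}(2). This proves (a). Property (d) follows from $\phi_k(Q)\subseteq\phi_k(U_y)$.

Let $f\in\CF_k$, and let $y_j$ be the chosen point in the main cell $j$ of $N_{k+1}$. By Proposition \ref{connecting}(1),
\[
\Bigl|f^{(k+1)}(y_j)-\sum_ym(y)_jf^{(k)}(y)\Bigr|\le\eta\sum_ym(y)_j.
\]
Multiply by $\rho(\gamma_{k+1}(j))$ and sum over $j$. We find that $\sum_jf^{(k+1)}(y_j)\rho(\gamma_{k+1}(j))$ is within $2^{-k-1}$ of $\theta_k(f)$. Together with \eqref{eq half} for $k+1$, this gives (e).

Finally suppose that $\theta_k(f)\gg0$, and let $y'\in N_{k+1}$. The function $f^{(k)}$ vanishes outside $Q$. With $t_j$ as in Proposition \ref{connecting}(4) we get
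\[
f^{(k+1)}(y')\ge\sum_jt_j\sum_ym(y)_j\bigl(f^{(k)}(y)-\eta\bigr)-\epsilon\sup|f^{(k)}|\sum_jt_j\ge0,
\]
since each inner sum is at least $\eta$. This is (f).
\end{proof}

Let $Z_0=M$. For $k\ge1$ let $Z_k$ be a standard atlas of $N_k$, with collars so thin that $\iota_c(O_c)$ misses all copies of the cells of $N_{k+1}$. Put $\CZ_k=Z_0\sqcup\cdots\sqcup Z_k$, and let $\pi_k:\CZ_k\to N_k$ be the natural map.

\begin{Definition}\label{def G}
Let $R_k=R(\pi_k)$, and let $R=\bigcup_kR_k$ with the inductive limit topology. Let $G_k$ and $G$ be the restrictions of $R_k$ and $R$ to $M$.
\end{Definition}

These are principal, second countable, Hausdorff \'etale groupoids, and $R_k$ is open in $R$. They are Lie groupoids, since all our maps are local diffeomorphisms. By Proposition \ref{construction}(d), every nonempty open subset of $M$ meets every orbit of $R$. In particular $G$ is minimal.

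Next we construct the twist. Let $k\ge1$ and $c\in\CC_k$. The \emph{charge} at $c$ of a twist over $R_k|_{Z_k}$ is its Chern number on the graph $\{(v,\iota_c(v)):v\in O_c\}\cong S^2\times\IR$.

\begin{Lemma}\label{charges}
Two twists over $R_k|_{Z_k}$ with the same charges are isomorphic.
\end{Lemma}

\begin{proof}
Choose unitary isomorphisms over the graphs. An arrow lying over $y\in B_k$ has the form $(v,y)(v',y)^{-1}$, where each of $(v,y)$ and $(v',y)$ is a unit or belongs to a graph. So the isomorphisms extend multiplicatively to all such arrows, and the extension is the identity on units. All remaining arrows are units, and the unit space is open.
\end{proof}

\begin{Proposition}\label{twist}
There is a twist $\Sigma$ over $R$ whose charge at $c\in\CC_k$ is $\delta(\gamma_k(c))$, for all $k\ge1$.
\end{Proposition}

\begin{proof}
Fix $k\ge0$. We first construct a twist $\Theta$ over the restriction of $R_{k+1}$ to $Z_k\sqcup Z_{k+1}$. In this manifold the preimage of $B_{k+1}$ is the complement of finitely many copies of cells $c'\in\CC_{k+1}$, where we count $D_{c'}\subseteq Z_{k+1}$ as a copy. Choose a Hermitian line bundle $L$ on this complement such that
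\begin{itemize}
\item $L$ has Chern number $\delta(\gamma_{k+1}(c'))$ on a small sphere around each copy of $c'$;
\item $L$ has Chern number zero on a small sphere around each puncture of $B_k$ and of $B_{k+1}$.
\end{itemize}
There is no obstruction on the noncompact components. On $Z_0=M$ the obstruction is the sum of the Chern numbers, which is $\delta(u)=0$.

For arrows lying over $B_{k+1}$ put $\Theta_{(v,v')}=L_v\otimes\overline{L_{v'}}$. On a thin shell around each copy of $c'$, identify $L$ with one fixed line bundle on a shell around $D_{c'}$. This trivializes $\Theta$, compatibly with multiplication, on the arrows that join corresponding points of these shells. Hence $\Theta$ extends as a trivial bundle across the arrows joining the copies.

The charge of $\Theta$ at $c'\in\CC_{k+1}$ is $\delta(\gamma_{k+1}(c'))$. If $k\ge1$, its charge at $c\in\CC_k$ is the Chern number of $L$ on $O_c$ minus that of $\iota_c^*L$. By \eqref{eq Phi} this equals
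\[
\sum_{c'}\Phi_k(c)_{c'}\,\delta(\gamma_{k+1}(c'))=\delta(\gamma_k(c)).
\]

Now suppose that $\Sigma$ has been defined over $R_k$, starting with the trivial twist over $R_0$. By Lemma \ref{charges} we may identify $\Sigma$ and $\Theta$ over $R_k|_{Z_k}$. For $v\in\CZ_k$ choose $a(v)\in Z_k$ with the same image in $N_k$. This can be done continuously near any given point. For $v\in Z_{k+1}$ put $a(v)=v$. For $(v,v')\in R_{k+1}$ define
\[
\Sigma_{(v,v')}=\Sigma_{(v,a(v))}\otimes\Theta_{(a(v),a(v'))}\otimes\Sigma_{(a(v'),v')},
\]
omitting an outer factor when its point lies in $Z_{k+1}$. Different choices of $a$ are canonically identified by multiplication. This gives a twist over $R_{k+1}$ that extends both $\Sigma$ and $\Theta$.
\end{proof}

\section{$K$-theory of $C^*(R_k,\Sigma)$}\label{s K stage}

In this section $k\ge1$ is fixed. For $x\in K_0(C^*(R_k,\Sigma))$ let $x_c$ be the constant value of $\rk x$ on $D_c$.

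\begin{Proposition}\label{K stage}
\begin{enumerate}[(i)]
\item The map $x\mapsto(x_c)_c$ is an isomorphism of $K_0(C^*(R_k,\Sigma))$ onto $\gamma_k^{-1}(K_0(A))\subseteq\IZ^{\CC_k}$.
\item $\rk x(y)=\sum_cx_c\langle c,y\rangle$ for $y\notin\beta(N_k)$.
\item $K_1(C^*(R_k,\Sigma))\cong\IZ^{P_k}/b(\IZ^{\CC_k})$. If $V\cong S^2\times\IR$ is open in $\CZ_k$ and $\pi_k(V)\subseteq B_k$, then the image of $([S^2],0)\in K_1(C_0(V))$ corresponds to the homology class of $\pi_k|_{S^2}$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We may pass to the full corner over $Z_k$. There the cells form a closed invariant set on which the groupoid is trivial. So we have an extension
\[
0\to I\to C^*(R_k|_{Z_k},\Sigma)\to\bigoplus_cC(D_c)\to0,
\]
in which $I$ contains $C_0(B_k)$ as a full corner. Since $K_0(I)=0$ and the cells are contractible, the six term sequence reduces to
\[
0\to K_0(C^*(R_k,\Sigma))\to\IZ^{\CC_k}\xrightarrow{\ \exp\ }\IZ^{P_k}\oplus\IZ\to K_1(C^*(R_k,\Sigma))\to0.
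\]
To compute $\exp$, compare with the subextension
\[
0\to C_0(O_c)\to C_0(D_c\cup O_c)\to C(D_c)\to0.
\]
There the exponential of the unit is the suspension of the trivial line bundle on $S^2$, which is $\pm([S^2],0)$. By \eqref{eq push} and Proposition \ref{twist}, up to a universal sign in each coordinate,
\[
\exp(x)=\bigl(b(\gamma_k(x)),\ \delta(\gamma_k(x))\bigr).
\]
The kernel is $\gamma_k^{-1}(K_0(A))$, which proves (i).

The range of $\gamma_k$ contains $z$, so the range of $\exp$ contains $(0,1)$. Hence the cokernel is $\IZ^{P_k}/b(\IZ^{\CC_k})$. The last assertion of (iii) follows from \eqref{eq push}.

Statement (ii) is clear for $y$ in a cell. For $y\in B_k$ let $D$ be a small ball about $y$. Narrowing the collars changes the algebra only up to Morita equivalence. After doing so we may regard $N_k$ as a block with base $B_k\setminus D$ and one additional cell $D$. The coordinate of the exponential map at the new puncture gives $\rk x(y)+\sum_cx_cw_c(y)=0$.
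\end{proof}

\section{$K$-theory of $C^*(G,\Sigma)$}\label{s K limit}

\begin{Theorem}\label{K limit}
The maps $\gamma_k$ induce an isomorphism $\gamma:K_0(C^*(G,\Sigma))\to K_0(A)$ with $\gamma([1]_0)=u$. Moreover $K_1(C^*(G,\Sigma))\cong K_1(A)$.
\end{Theorem}

\begin{proof}
Since $M$ meets every orbit, $C^*(G,\Sigma)$ is a full corner in $C^*(R,\Sigma)$. The latter is the inductive limit of the algebras $C^*(R_k,\Sigma)$.

Apply \eqref{eq rank} at an interior point of a cell of $N_{k+1}$. By Proposition \ref{K stage}(ii) and \eqref{eq Phi}, the connecting map on $K_0$ is the restriction of $\Phi_k$. Propositions \ref{K stage}(i) and \ref{construction}(a) then show that the limit is $K_0(A)$. The projection $1_M$ has rank function $(q_1)_*1$ on $N_1$, so its class is $\Phi_0(M)$, and $\gamma_1(\Phi_0(M))=u$. (Here $\Phi_0$ is the map \eqref{eq Phi} associated with $\phi_0$.)

For $K_1$, let $V\subseteq B_k$ be a thin shell about $p\in P_k$. Apply Proposition \ref{K stage}(iii) to $V$ at the stages $k$ and $k+1$. By Proposition \ref{construction}(b), the connecting map takes the class of $p$ to the class of $p$. So the limit is $H/b(\Lambda)\cong K_1(A)$.
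\end{proof}

\section{Invariant measures on $G^{(0)}$}\label{s measures}

We show that the maps $\theta_k$ converge, and that their limit identifies $T$ with the space of invariant probability measures.

\begin{Lemma}\label{pairing}
Let $p$ be a projection in a matrix algebra over $C^*(G_k,\Sigma)$, and let $f=\Tr\IE(p)\in C(M,\IR)$. Then $\theta_l(f)=\rho(\gamma([p]_0))$ for all $l\ge\max\{k,1\}$.
\end{Lemma}

\begin{proof}
The value $f^{(l)}(y)$ is the trace of $p$ in the representation at $y$. So $f^{(l)}=\rk x$, where $x$ is the class of $p$ in $K_0(C^*(R_l,\Sigma))$. By Propositions \ref{K stage}(ii) and \ref{construction}(c),
\[
\theta_l(f)=\sum_cx_c\sum_{y\in Y_l}\langle c,y\rangle\rho(\lambda_l(y))=\rho(\gamma_l(x)).\qedhere
\]
\end{proof}

In particular $\theta_l(1)=1$. The $\theta_l$ are positive, so they are contractions. By Proposition \ref{construction}(e) they converge pointwise to a positive unital map
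\[
\theta:C(M,\IR)\to\Aff T.
\]
By (e) and (g), the closure of the range of $\theta$ contains $\rho(\Lambda)$. Hence $\theta$ has dense range. For $\tau\in T$ let $\mu_\tau$ be the probability measure given by $\mu_\tau(f)=\theta(f)(\tau)$.

\begin{Theorem}\label{measures}
The map $\tau\mapsto\mu_\tau$ is an affine homeomorphism of $T$ onto the space of $G$-invariant probability measures on $M$.
\end{Theorem}

\begin{proof}
Let $f$ be supported in the range of an open bisection of $G_k$, and let $f'$ be its translate by this bisection. Then $f^{(l)}=(f')^{(l)}$ for $l\ge k$, so $\theta(f)=\theta(f')$. Thus $\mu_\tau$ is invariant. The map $\tau\mapsto\mu_\tau$ is affine and continuous. It is injective because $\theta$ has dense range.

Let $\mu$ be an invariant probability measure. The orbits of $G_k$ are finite, and invariance gives
\[
\mu(f)=\int_M\frac{f^{(k)}(q_k(x))}{1^{(k)}(q_k(x))}\,d\mu(x).
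\]
Suppose that $f\in\bigcup_k\CF_k$ and $\theta(f)\gg0$. For large $k$ we have $f\in\CF_k$ and $\theta_k(f)\gg0$. Then $f^{(k+1)}\ge0$ by Proposition \ref{construction}(f), and so $\mu(f)\ge0$.

By density, $\theta(f)\ge0$ implies $\mu(f)\ge0$ for every $f\in C(M,\IR)$. So $\mu$ factors through a positive unital functional on the range of $\theta$. This extends to a state on $\Aff T$, which is evaluation at some $\tau\in T$. Then $\mu=\mu_\tau$.
\end{proof}

\section{Identifying $C^*(G,\Sigma)$}\label{s identifying}

We can now prove our main result.

\begin{Theorem}\label{main theorem}
Let $A$ be a unital, stably finite, classifiable $C^*$-algebra with $K_0(A)$ torsion free. Let $M$ be a closed connected orientable three-manifold. There are a minimal principal \'etale Lie groupoid $G$ with $G^{(0)}=M$, and a twist $\Sigma$ over $G$, such that $C^*(G,\Sigma)\cong A$. In particular, $A$ has a $C^*$-diagonal with spectrum $M$.
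\end{Theorem}

Let $G$ and $\Sigma$ be as in Definition \ref{def G} and Proposition \ref{twist}. We first check that Theorem \ref{classification} applies.

\begin{Lemma}\label{classifiable}
$C^*(G,\Sigma)$ is unital, stably finite and classifiable.
\end{Lemma}

\begin{proof}
It is separable and unital, and it is infinite dimensional because it contains $C(M)$. It is simple because $G$ is minimal and principal. It has a tracial state by Theorem \ref{measures}, so it is stably finite.

Since $M$ is compact, the fibers of $q_k$ have bounded cardinality. So $C^*(G_k,\Sigma)$ is subhomogeneous, with spectrum $q_k(M)$. For each $n$, its irreducible representations of dimension $n$ form a locally compact Hausdorff subspace of the three-manifold $N_k$. This space has dimension at most three. By \cite{win1}, $C^*(G_k,\Sigma)$ has decomposition rank at most three. The same is then true of the inductive limit $C^*(G,\Sigma)$ (\cite{kirwin}), which therefore has finite nuclear dimension. As an inductive limit of type I algebras, it satisfies the UCT.
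\end{proof}

\begin{proof}[Proof of Theorem \ref{main theorem}]
Theorem \ref{K limit} identifies the $K$-groups and the class of the unit with those of $A$. Since $G$ is principal, Theorem \ref{measures} shows that $\tau\mapsto\mu_\tau\circ\IE$ is an affine homeomorphism of $T(A)$ onto $T(C^*(G,\Sigma))$.

The group $K_0(C^*(G,\Sigma))$ is generated by classes of projections $p$ in matrix algebras over the $C^*(G_k,\Sigma)$. For such $p$, Lemma \ref{pairing} gives
\[
\mu_\tau(\Tr\IE(p))=\rho_A(\gamma([p]_0))(\tau).
\]
So the pairings agree. The theorem follows from Lemma \ref{classifiable} and Theorem \ref{classification}.
\end{proof}

\begin{Corollary}
Let $A$ be an infinite dimensional simple unital AF algebra, the Jiang--Su algebra, or an irrational rotation algebra. Every closed connected orientable three-manifold is the spectrum of a $C^*$-diagonal in $A$. In particular this holds for the CAR algebra and for the Effros--Shen algebras.
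\end{Corollary}

\begin{Remark}
The twist was used only to cancel the summand $\IZ$ of $K_1(C_0(B_k))$. Omit the summand $\IZ z$ from $\Lambda$ and take $\Sigma$ to be trivial. The same computations then give the invariant of $A$, with $K_1(A)$ replaced by $K_1(A)\oplus\IZ$. The construction depends only on the invariant. So if $A$ is as in Theorem \ref{main theorem} and $K_1(A)$ has a direct summand $\IZ$, then $A$ is the untwisted $C^*$-algebra of a minimal principal \'etale Lie groupoid over $M$.
\end{Remark}

\begin{Remark}
Our blocks have simply connected bases, and for this reason their $K_0$-groups are torsion free. We do not know whether Theorem \ref{main theorem} holds for algebras with torsion in $K_0$. Nor do we know whether the CAR algebra has a diagonal whose spectrum is a circle or a closed surface.
\end{Remark}

\end{document}
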